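\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\def\Sch{Schr\"odinger }
\def\K{K\"ahler }

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{prop}[theo]{{\sc Proposition}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{remark}[theo]{{\sc Remark}}
\numberwithin{equation}{section}

\title[The one-dimensional Schr\"odinger map flow with rough data]
{On the one-dimensional Schr\"odinger map flow at and below the scaling regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the \Sch map flow from the line or the circle into the round sphere is globally well-posed for large data in the scaling-critical space $H^{1/2}$. On the line we determine exactly to which $L^2$ data the flow extends by continuity. They are the zeros of a conserved quantity, and they include all step functions without antipodal jumps. On the circle the flow extends to such data modulo translations. In particular, closed $C^1$ curves and closed polygons that do not double back have a canonical global binormal flow.
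\end{abstract}

\maketitle

\section{Introduction}

This article determines how rough the data of the one-dimensional \Sch map flow may be when the target is the round sphere. First, on the real line we give a necessary and sufficient condition for a map of class $L^2$ to have an evolution that is a strong limit of smooth solutions. Second, we show that on the circle the same condition is sufficient modulo translations. Third, we deduce global well-posedness in the scaling-critical Sobolev space on both domains. No smallness is assumed.

Let $M$ be $\R$ or $S^1=\R/\Z$. The space of maps from $M$ to a \K manifold carries a symplectic form and a compatible $L^2$ metric, and the \Sch map flow is the Hamiltonian flow of the Dirichlet energy. For the target $S^2\subset\R^3$ it is the equation of the Heisenberg ferromagnet,
\begin{equation}\label{SM}
u_t=u\times u_{xx}=j_x,\qquad j:=u\times u_x .
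\end{equation}
The scaling $u(t,x)\mapsto u(c^2t,cx)$ preserves the equation and the $\dot H^{1/2}$ norm.

For $s\ge0$ put $X^s=H^s(S^1,S^2)$ if $M=S^1$. If $M=\R$, fix a smooth map $Q:\R\to S^2$ equal to constants $Q_\pm$ for $\pm x\ge1$, with $Q_+\ne-Q_-$, and put
$$
X^s=\{u:\R\to S^2\;:\;u-Q\in H^s\}.
$$
Write $X=X^0$ and $X^\infty=\bigcap_s X^s$, and let $\|\cdot\|$ be the norm of $L^2(M)$. The complete metric space $X$ contains $X^\infty$ as a dense subset. By a \emph{smooth solution} we mean a $C^\infty$ solution of \eqref{SM} that lies in $C^0(\R,X^s)$ for all $s$.

\begin{theo}\label{SmoothThm}
{\rm(See \cite{SSB,ZGT,CSU,RRS}.)}
Every $u_0\in X^\infty$ is the initial value of a unique smooth solution $t\mapsto\Phi_tu_0$.
\end{theo}

Ding \cite{D} conjectured that the one-dimensional flow is global for every compact \K target. Rodnianski, Rubinstein and Staffilani \cite{RRS} proved this in $H^k$, $k\ge2$, on the line, and on the circle when the target is a Riemann surface. Wang and Zhou \cite{WZ} settled the remaining case. There remains the question of where this flow is defined in the completed phase space $X$.

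For the sphere, previous work on rough data follows three lines. The first uses the Hasimoto transform, which turns $u_x$ into a solution of the focusing cubic nonlinear \Sch equation (NLS); see \cite{CSU,NSVZ}. Harrop-Griffiths, Killip and Visan \cite{HKV} proved that NLS is globally well-posed in $H^r(\R)$ for $r>-1/2$. This corresponds formally to $u\in X^s$ with $s>1/2$. At $r=-1/2$, NLS is ill-posed \cite{O}.

The second line concerns special data with jumps. It includes the self-similar solutions of Guti\'errez, Rivas and Vega \cite{GRV}, and the solutions of Banica and Vega for small perturbations of a corner \cite{BV1} and for polygonal lines with vertices at integer arclength \cite{BV2}. For regular closed polygons, de la Hoz and Vega \cite{dHV} gave a description that assumes uniqueness.

The third is due to Jerrard and Smets \cite{JS1,JS2}. They constructed generalized binormal flows of rectifiable curves and proved weak--strong stability, modulo translations, around a sufficiently regular solution. They also showed that on the circle the flow is discontinuous in the weak topology of $H^{1/2}$. As far as we know, well-posedness in $X^{1/2}$ was open on both domains, even for small data.

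To state our results, let $\pi_mv=v-(v\cdot m)m$. For $u\in X$ and $\kappa>0$ consider the equation
\begin{equation}\label{Bike}
m_x=\kappa\,\pi_mu,\qquad m:M\to S^2,
\end{equation}
and set
$$
R(\kappa,u)=\tfrac12\|u-m\|^2,\qquad D(u)=\inf_{\kappa>0}R(\kappa,u).
$$
On the line $m$ is the unique solution with $m(-\infty)=Q_-$. On the circle it is a periodic solution that minimizes $\|u-m\|$. We call $u$ \emph{taut} if $D(u)=0$. Our main results are the following.

\begin{theo}\label{LineThm}
Let $M=\R$, and let $u_0^\nu\in X^\infty$ converge in $X$ to $u_0$.

{\rm(a)} If $u_0$ is taut, then $\Phi_tu_0^\nu$ converges in $X$, locally uniformly in $t\in\R$, to a limit that depends only on $u_0$. The limits form a jointly continuous flow on the set of taut maps, and this flow conserves every $R(\kappa,\cdot)$.

{\rm(b)} If $u_0$ is not taut, then for almost every $t$ the sequence $\Phi_tu_0^\nu$ does not converge in $X$.
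\end{theo}

\begin{theo}\label{CircleThm}
Let $M=S^1$. Statement {\rm(a)} above holds in the quotient $X/S^1$, whose metric is $\min_b\|u-v(\cdot+b)\|$.

Moreover, let $\gamma_0^\nu:S^1\to\R^3$ be smooth closed unit-speed curves that converge in $H^1$ to a curve with taut tangent. Then the solutions of the binormal flow $\gamma_t=\gamma_x\times\gamma_{xx}$ with data $\gamma_0^\nu$ converge in $H^1(S^1,\R^3)/S^1$, locally uniformly in $t$. The limit does not depend on the approximating sequence.
\end{theo}

\begin{theo}\label{SobThm}
Let $M$ be $\R$ or $S^1$, and let $\frac12\le s<1$. Then $\Phi$ extends uniquely to a jointly continuous flow on $X^s$. Its trajectories satisfy $u_t=(u\times u_x)_x$ in distributions, and $\sup_{t\in\R}\|u_x(t)\|_{H^{s-1}}<\infty$. For $0\le s<\frac12$ there is no continuous extension to $X^s$.
\end{theo}

On the circle the last assertion is due to Jerrard and Smets \cite{JS1}. Their result also shows that the quotient in Theorem \ref{CircleThm} is necessary.

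We will see that $D$ is upper semicontinuous, so the taut maps form a dense $G_\delta$ in $X$. They include the following explicit classes.

\begin{prop}\label{Examples}
A map $u\in X$ is taut in each of the following cases.

{\rm(i)} $u\in X^{1/2}$.

{\rm(ii)} $u\cdot e\ge c>0$ almost everywhere for some smooth $e:M\to S^2$. If $M=\R$, we require $e=Q$ outside a compact set.
\end{prop}

By a partition of unity, (ii) covers every map that has one-sided limits everywhere, has no antipodal jump, and (on the line) tends to $Q_\pm$ at $\pm\infty$. On the circle it covers the tangent of every curve that is locally a Lipschitz graph. Such a closed curve can be approximated as in Theorem \ref{CircleThm} by mollifying, rescaling and reparametrizing.

In contrast, suppose that $u$ equals $Q_-$ for $x<0$ and $-Q_-$ on $(0,1)$. Then $m=Q_-$ up to $x=1$, so
\begin{equation}\label{Spur}
D(u)\ge2 .
\end{equation}

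\begin{remark}{\rm
If $\gamma_x=u$, then \eqref{Bike} describes a bicycle of length $1/\kappa$ whose front wheel follows $\gamma$ and whose frame points along $m$; see \cite{Tab,BLPT}. The rear wheel travels a signed distance that falls short of the length of $\gamma$ by $R(\kappa,u)$. So tautness says that the curve never doubles back, as seen by short bicycles. The recovery of length from this kind of hyperbolic development appears in the work of Hambly and Lyons \cite{HL}. In the ferromagnet an antipodal jump is a sharp domain wall. Theorem \ref{LineThm}(b) is in line with the logarithmically enhanced spreading of such walls found in \cite{GMI}.
}\end{remark}

We now describe the proofs. They work with the map itself and use neither a frame nor a dispersive estimate.

First, the Lax pair of Takhtajan \cite{T} shows that $R(\kappa,u)$ is conserved. It also bounds the $L^2$ modulus of continuity of $u$, whatever the size of $u$. This gives compactness of the orbits of taut data.

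Second, to identify the limit we follow the method of commuting flows of Killip and Visan \cite{KV,HKV}. Their flows are built from a Green's function, which we cannot bound here. We use instead the iterates of a B\"acklund transformation, which only rotates $u$ pointwise. Such transformations have served as time steps for discrete curves in \cite{Ho,PSW}.

Third, below $H^{1/2}$ the current $j$ has no meaning, so we cannot compare the two evolutions by testing $u$ against functions of $x$. We test the track of the rear wheel against functions of its own signed arclength, and then $j$ cancels. The idea that parametrization-invariant quantities behave better is due to Jerrard and Smets. Our quantities retain the parametrization, and they allow a comparison in which neither solution is regular.

Finally, for a map that is not taut, the missing length would have to travel with a speed proportional to the imaginary part of the spectral parameter. That parameter is arbitrary, which is incompatible with strong convergence.

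Sections \ref{SecLine} and \ref{SecNot} prove the two parts of Theorem \ref{LineThm}. Section \ref{SecCircle} treats the circle. Section \ref{SecSob} proves Proposition \ref{Examples} and Theorem \ref{SobThm}. Section \ref{SecOther} discusses the limits of the method.

\section{Taut maps of the real line into the sphere}\label{SecLine}

For $v\in\C^3$ put
$$
\hat v=\begin{pmatrix}v_3&v_1-iv_2\\ v_1+iv_2&-v_3\end{pmatrix},
\qquad\text{so that}\qquad
\hat v\hat w=(v\cdot w)I+i\,\widehat{v\times w}.
$$
For $\psi\in\C^2\setminus\{0\}$ define $[\psi]\in S^2$ by $[\psi]\cdot v=\psi^*\hat v\psi/|\psi|^2$. If $\psi'=\frac12\hat Z\psi$ with $Z\in\C^3$, the product rule above gives, for $m=[\psi]$,
\begin{equation}\label{Proj}
2(\log|\psi|)'=m\cdot\re Z,\qquad m'=\pi_m\re Z+m\times\im Z .
\end{equation}

The Lax pair is
\begin{align}
\psi_x&=\tfrac\lambda2\,\hat u\,\psi,\label{LaxX}\\
\psi_t&=\tfrac12(\lambda\hat j-i\lambda^2\hat u)\,\psi .\label{LaxT}
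\end{align}
Its compatibility condition is $\lambda(u_t-j_x)+i\lambda^2(u_x+u\times j)=0$. For a smooth unit vector field $u$ and a field $j\perp u$, this holds for all $\lambda$ exactly when \eqref{SM} holds.

We write $\lambda=\kappa+i\xi$, always with $\kappa>0$. By \eqref{Proj}, the quantities $m=[\psi]$ and $y=\frac2\kappa\log|\psi|$ satisfy
\begin{equation}\label{my}
m_x=\kappa\,\pi_mu+\xi\,m\times u,\qquad
y_x=u\cdot m,\qquad y_t=j\cdot m+2\xi\,u\cdot m .
\end{equation}

For the rest of this section $M=\R$. Fix unit vectors $\varphi_\pm\in\C^2$ with $[\varphi_\pm]=Q_\pm$.

\begin{lem}\label{Jost}
For $u\in X$ and $\re\lambda>0$, equation \eqref{LaxX} has a unique solution $\psi$, the Jost solution, for which $\varphi:=e^{-\lambda x/2}\psi$ tends to $\varphi_-$ at $-\infty$. At $+\infty$, $\varphi$ tends to $a(\lambda,u)\varphi_+$ for a scalar $a(\lambda,u)$. Both $\varphi(x)$ and $a$ are holomorphic in $\lambda$ and continuous in $u$, and $a(\cdot,u)\not\equiv0$.

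Where $a\ne0$, the map $m_\lambda:=[\psi]$ lies in $X$ and depends continuously on $u$. The same is true with $X^k$ in place of $X$, for every $k\in\mathbb N$.
\end{lem}

\begin{proof}
On the half-line $\pm x\ge1$ choose coordinates in which $Q_\pm=(0,0,1)$ and $\varphi_\pm=(1,0)$. Write $\varphi=(p,q)$, $v=u_1+iu_2$ and $g=1-u_3=\frac12|u-Q|^2$. Then
$$
p_x=\tfrac\lambda2(-gp+\bar vq),\qquad q_x=-\lambda q+\tfrac\lambda2(vp+gq).
$$
Let $I$ be a half-line in this region and put $\alpha=\|u-Q\|_{L^2(I)}$. Integrate from the left end of $I$, and use the norm $\|p\|_\infty+\|q\|_\infty+\kappa^{1/2}\|q\|_{L^2(I)}$. By Young's inequality the Duhamel operator has norm at most $C|\lambda|(\kappa^{-1/2}\alpha+\alpha^2)$. It is therefore a contraction if $I$ is far enough out, locally uniformly in $(\lambda,u)$.

This gives the solution near $-\infty$, and shows that $e^{-\lambda x/2}\psi$ converges to a multiple of $\varphi_+$ at $+\infty$ for every solution $\psi$. It also gives holomorphy and continuity. Uniqueness holds because two solutions that decay at $-\infty$ have zero Wronskian. When $\lambda=\kappa\to0$, the operator norm tends to zero on the whole of both half-lines, so $a(\kappa,u)\to\varphi_+^*\varphi_-$. This is nonzero since $Q_+\ne-Q_-$.

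By \eqref{my}, $|\varphi|$ decreases from $1$ to $|a|$. If $a\ne0$, then $m_\lambda-Q_\pm$ is a smooth function of $(p,q)$ that vanishes for $q=0$, which gives the claim in $X$. The claim in $X^k$ follows by differentiating the first equation in \eqref{my}.
\end{proof}

If $[\psi]\to Q_-$ at $-\infty$, then $\psi$ decays there by \eqref{my}. Hence for real $\lambda$, $m_\lambda$ is the solution of \eqref{Bike} used in the introduction. In general put
$$
\rho_\lambda=1-u\cdot m_\lambda=\tfrac12|u-m_\lambda|^2\in[0,2],\qquad R(\lambda,u)=\int\rho_\lambda\,dx .
$$
By \eqref{my},
\begin{equation}\label{Trace}
-2\log|\varphi(x)|=\kappa\int_{-\infty}^x\rho_\lambda,\qquad -2\log|a(\lambda,u)|=\kappa R(\lambda,u).
\end{equation}
Thus $R(\lambda,\cdot):X\to[0,\infty]$ is continuous, and $D$ is finite and upper semicontinuous. Also $\kappa R(\lambda,u)$ is a nonnegative superharmonic function of $\lambda$, so the following classical theorem applies to it. We call a set $E\subset[1,\infty)$ \emph{thin} if $\int_Edr/r<\infty$.

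\begin{theo}\label{Hayman}
{\rm(See \cite{H}.)}
Let $v\not\equiv\infty$ be nonnegative and superharmonic in $\re\lambda>0$, and let $d=\inf v(\lambda)/\re\lambda$. Then $v(re^{i\theta})/r\to d\cos\theta$, uniformly in $\theta$, as $r\to\infty$ outside a thin set.
\end{theo}

Consequently $D(u)$ is the infimum of $R(\cdot,u)$ over the whole half-plane. Moreover, for each $|\theta|<\pi/2$,
\begin{equation}\label{Rays}
R(re^{i\theta},u)\to D(u)\quad\text{as $r\to\infty$ outside a thin set.}
\end{equation}
For real $\kappa$, \eqref{Bike} gives $\|m_x\|\le\kappa\|u-m\|$. Hence
\begin{equation}\label{Equi}
\|u(\cdot+z)-u\|\le(2+\kappa|z|)\sqrt{2R(\kappa,u)} .
\end{equation}

Now let $u$ be a smooth solution, and let $\psi$ solve \eqref{LaxX}--\eqref{LaxT} with $\psi(0,\cdot)$ the Jost solution. As $x\to\pm\infty$, the matrix in \eqref{LaxT} tends to $-\frac i2\lambda^2\hat Q_\pm$, locally uniformly in $t$. It follows that
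\begin{equation}\label{Cons}
e^{i\lambda^2t/2}\psi(t,\cdot)\text{ is the Jost solution of }u(t),\qquad a(\lambda,u(t))=a(\lambda,u(0)).
\end{equation}
In particular $R(\lambda,\cdot)$ is conserved.

Next we introduce the time step. For $\delta>0$ put
$$
\lambda_\delta=(1-i)/\delta,\qquad \eps=\delta^2/2 .
$$
If $a(\lambda_\delta,u)\ne0$, let $m=m_{\lambda_\delta}$ and define
$$
\B u=u-\delta m_x=(u\cdot m)m+m\times u .
$$
This is the rotation of $u$ about $m$ through a right angle. By Lemma \ref{Jost}, $\B$ is continuous in $X$ and in each $X^k$. The associated Darboux matrix is
$$
P(\mu)=I-\tfrac{\mu\delta}2(iI+\hat m).
$$
Its eigenvalue is $1-\mu/\lambda_\delta$ where $\hat m=1$, and $1+\mu/\bar\lambda_\delta$ where $\hat m=-1$. The next lemma is classical, but we need these exact formulas.

\begin{lem}\label{Darboux}
Let $u$ be a smooth solution with $a(\lambda_\delta,u(0))\ne0$. Then $u^+(t)=\B(u(t))$ is a smooth solution, with current $j^+=j-\delta m_t$. If $\psi$ solves the Lax pair of $u$ with parameter $\mu$, then $P(\mu)\psi$ solves that of $u^+$. Finally, $a(\mu,u^+)=a(\mu,u)$ for all $\mu$.
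\end{lem}

\begin{proof}
Write $\pi=\pi_m$ and $J=m\times{}$. By \eqref{Proj} and \eqref{Cons},
$$
\delta m_x=(1-J)\pi u,\qquad \delta m_t=(1-J)\pi j-\tfrac2\delta\pi u .
$$
Define $j^+=j-\delta m_t=(j\cdot m)m+J\pi j+\frac2\delta\pi u$. Then $u^+\cdot j^+=u\cdot j=0$.

For any vectors with $v^+\cdot m=v\cdot m$, the product rule gives
$$
\hat v^+P-P\hat v=\widehat{v^+-v}-\tfrac{i\mu\delta}2\,\hat r,\qquad r=(1-J)\pi v^+-(1+J)\pi v .
$$
For $v=u$ we find $r=0$, and for $v=j$ we find $r=2m_x$. Therefore
$$
\tfrac\mu2(\hat u^+P-P\hat u)=-\tfrac{\mu\delta}2\hat m_x=P_x,
$$
$$
\tfrac\mu2(\hat j^+P-P\hat j)-\tfrac{i\mu^2}2(\hat u^+P-P\hat u)=-\tfrac{\mu\delta}2\hat m_t=P_t .
$$
Since $P$ is invertible for all but two values of $\mu$, the Lax pair of $(u^+,j^+)$ is compatible. So $u^+$ solves \eqref{SM}.

At both ends of the line $m\to Q_\pm$, so $P\varphi_\pm\to(1-\mu/\lambda_\delta)\varphi_\pm$. For $\mu\ne\lambda_\delta$, the matrix $(1-\mu/\lambda_\delta)^{-1}P$ therefore maps the Jost solution to the Jost solution, and $a$ is unchanged. The case $\mu=\lambda_\delta$ follows by continuity.
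\end{proof}

We now compare $\B$ with the flow. Fix a real $\kappa>0$ and $f\in C_c^\infty(\R,\R^3)$. Let $u\in X$ satisfy $R(\kappa,u)\le1$, and let $\psi$ be a nonzero multiple of its Jost solution at $\kappa$. With $n=[\psi]$ and $y=\frac2\kappa\log|\psi|$, set
$$
F(u,\psi)=\int f(y)\cdot n\;y_x\,dx,\qquad
K(u,\psi)=\kappa\int f'(y)\cdot(u\times n)\,y_x\,dx .
$$
Since $y_x=1-\rho_\kappa$, the function $y-x$ oscillates by at most $1$. So both integrals extend over an interval whose length is bounded in terms of $f$.

For $\delta\le\min(1,1/\kappa)$, the matrix $P(\kappa)$ is a constant multiple of $e^{-w\hat m}$, where
\begin{equation}\label{w}
w=\tfrac12\log\frac{1+\kappa/\bar\lambda_\delta}{1-\kappa/\lambda_\delta}
=\tfrac\kappa2\big(\delta+i\kappa\eps+O(\delta^3)\big).
\end{equation}

\begin{lem}\label{Step}
Along a smooth solution, with $\psi$ solving \eqref{LaxT}, we have $\frac d{dt}F=K$ and $|K|\le C$. If $u\in X^\infty$ and $a(\lambda_\delta,u)\ne0$, then
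$$
\big|F(\B u,e^{-w\hat m}\psi)-F(u,\psi)-\eps K(u,\psi)\big|\le C\eps\big(\delta+R(\lambda_\delta,u)^{1/2}\big).
$$
The constant $C$ depends only on $f$ and $\kappa$.
\end{lem}

\begin{proof}
Consider smooth families $\gamma(\theta,x)\in\R^3$ and $\psi(\theta,x)\ne0$ with
$$
\psi_x=\tfrac\kappa2\hat Z\psi,\qquad\psi_\theta=\tfrac\kappa2\hat W\psi .
$$
Define $n$ and $y$ as above, and let $\Gamma=\gamma-n/\kappa$. By \eqref{Proj},
\begin{equation}\label{Gamma}
y_x=n\cdot\re Z,\qquad \Gamma_x=y_xn+(\gamma_x-\re Z)-n\times\im Z .
\end{equation}
The same formulas hold with $(\theta,W)$ in place of $(x,Z)$. An integration by parts gives
\begin{equation}\label{Stokes}
\frac d{d\theta}\int f(y)\cdot\Gamma_x\,dx=\int f'(y)\cdot\Omega\,dx,\qquad
\Omega:=y_\theta\Gamma_x-y_x\Gamma_\theta .
\end{equation}
When $Z=\gamma_x$, the integral on the left is $F$.

For the flow take $\theta=t$,$$
\gamma_x=Z=u,\qquad\gamma_t=j,\qquad W=j-i\kappa u .
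$$
Then $\Gamma_x=y_xn$ and $\Gamma_t=y_tn+\kappa\,n\times u$. The term $y_t=j\cdot n$ cancels in $\Omega$, and $\Omega=\kappa y_x\,u\times n$. This proves the first claim.

For the B\"acklund transformation let $\gamma_x=u$. For $0\le\theta\le1$ take
$$
\gamma(\theta)=\gamma-\theta\delta m,\qquad\psi(\theta)=A\psi,\qquad
A=\cosh(\theta w)-\sinh(\theta w)\hat m=e^{-\theta w\hat m}.
$$
At $\theta=0$ we have $Z=\gamma_x$, and by Lemma \ref{Darboux} the same holds at $\theta=1$.

Put $d=|u-m|$, so that $|m_x|\le\sqrt2\,d/\delta$. By \eqref{w},
$$
A_xA^{-1}=-\tfrac\kappa2\theta\delta\,\hat m_x+O(\delta d),\qquad A\hat uA^{-1}=\hat u+O(\delta d).
$$
Since $\frac\kappa2\hat Z=A_xA^{-1}+\frac\kappa2A\hat uA^{-1}$, we obtain $Z=\gamma_x(\theta)+O(\delta d)$. Also
$$
W=-\tfrac2\kappa wm=\gamma_\theta-i\kappa\eps m+O(\delta^3).
$$
Hence \eqref{Gamma} gives
$$
\Gamma_x=y_xn+O(\delta d),\qquad
\Gamma_\theta=y_\theta n+\kappa\eps\,n\times m+O(\delta^3),\qquad y_\theta=O(\delta).
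$$
Therefore $\Omega=\kappa\eps\,y_x\,m\times n+O(\eps(d+\delta))$.

As $\theta$ varies, $n$ and $y$ change by $O(\delta)$, and $y_x$ changes by $O(d+\delta)$. So we may replace $m$ by $u$ and freeze these quantities at $\theta=0$, with an error of the same size. Now integrate \eqref{Stokes} in $\theta$ and use $\|d\|^2=2R(\lambda_\delta,u)$.
\end{proof}

The next estimate is the key to all the existence results. It involves no derivative of $u$.

\begin{prop}\label{Compare}
Let $u$ be a smooth solution with $R(\kappa,u(0))\le1$ and $R(\lambda_\delta,u(0))<1$, where $\delta\le\min(1,1/\kappa)$. Let $\psi$ solve its Lax pair at $\kappa$, with $\psi(0,\cdot)$ a nonzero multiple of the Jost solution. Starting from $(u^{(0)},\psi^{(0)})=(u,\psi)$, define
$$
u^{(k+1)}=\B u^{(k)},\qquad\psi^{(k+1)}=e^{-w\hat m^{(k)}}\psi^{(k)},\qquad F_k(t)=F(u^{(k)}(t),\psi^{(k)}(t)),
$$
where $m^{(k)}$ is the map $m_{\lambda_\delta}$ of $u^{(k)}$. Then for $t\ge0$ and $k=\lfloor t/\eps\rfloor$,
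\begin{equation}\label{Key}
|F_0(t)-F_k(0)|\le C(f,\kappa)\,(1+t)\big(\delta+R(\lambda_\delta,u(0))^{1/2}\big).
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{Darboux} and \eqref{Cons}, each $u^{(k)}$ is a smooth solution, $\psi^{(k)}$ solves its Lax pair, and $R(\cdot,u^{(k)}(t))$ is independent of $k$ and $t$. Put $\eta=\delta+R(\lambda_\delta,u(0))^{1/2}$. Lemma \ref{Step} gives, for all $k$ and $t$,
$$
|F_k'|\le C,\qquad|F_{k+1}-F_k-\eps F_k'|\le C\eps\eta .
$$
Let $\bar F_k$ be the mollification of $F_k$ in $t$ at scale $\delta$. It satisfies the same two bounds, as well as $|\bar F_k-F_k|\le C\delta$ and $|\bar F_k''|\le C/\delta$. By Taylor's formula,
$$
|\bar F_{k+1}(t)-\bar F_k(t+\eps)|\le C\eps\eta+C\eps^2/\delta\le C\eps\eta .
$$
Summing $k$ such inequalities gives $|\bar F_k(0)-\bar F_0(k\eps)|\le Ck\eps\eta$, and \eqref{Key} follows.
\end{proof}

From now on in this section we take $\psi(0,\cdot)$ to be the Jost solution itself. Since $\kappa$ is real, \eqref{Trace} and \eqref{Cons} give $y=x-\int_{-\infty}^x\rho_\kappa$ at all times. Thus $|y-x|\le R(\kappa,u)$. Also $n\,y_x=u-\pi_nu$ and $|\pi_nu|\le|u-n|$. Hence
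\begin{equation}\label{Near}
\Big|F_0(t)-\int f\cdot u(t)\,dx\Big|\le C_f\,R(\kappa,u(0))^{1/2},
\end{equation}
where $C_f$ does not depend on $\kappa$.

\begin{lem}\label{Compact}
Let $u_0^\nu\in X^\infty$ converge in $X$ to a taut map $u_0$. Then for each $T$ the set $\{\Phi_tu_0^\nu:\nu\ge1,\ |t|\le T\}$ is precompact in $X$.
\end{lem}

\begin{proof}
Given $\eta\in(0,1)$, choose $\kappa$ with $R(\kappa,u_0)<\eta$. Then $R(\kappa,\Phi_tu_0^\nu)<\eta$ for all $t$ and all large $\nu$. Since the remaining finitely many trajectories are compact, \eqref{Equi} gives equicontinuity in $L^2$. By the Kolmogorov--Riesz criterion it remains to prove tightness.

Let $u=\Phi_tu_0^\nu$ with $\nu$ large. For smooth $\chi:\R\to[0,1]$ put
$$
H_\chi(t)=\int\chi(y)\,|n-Q(y)|^2\,y_x\,dx .
$$
Replacing $y_x$ by $1$ changes this by at most $4\eta$. If $\chi$ has compact support, then $H_\chi=2\int\chi-2F$ with $f=\chi Q$. Since $|Q(y)\cdot(u\times n)|\le|n-Q(y)|\,|u-n|$, Lemma \ref{Step} gives
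$$
|H_\chi'|\le C\kappa\Big(\|\chi'\|_\infty\|n-Q(y)\|+\sup_{[-1,1]}\chi\Big).
$$
Multiplying by slowly varying cutoffs, we extend the time integral of this inequality to all $\chi$ that are constant near infinity.

Taking $\chi=1$ shows that $\|n-Q(y)\|\le C(\kappa,T)$ for $|t|\le T$. Next take $\chi=0$ on $[-L,L]$, $\chi=1$ outside $[-2L,2L]$ and $|\chi'|\le2/L$, with $L\ge3$. Using $\|u-n\|^2\le2\eta$ and $|y-x|\le1$, we get
$$
\int_{|x|\ge2L+1}|u(t)-Q|^2\le C\eta+C\int_{|x|\ge L-1}|u_0^\nu-Q|^2+C(\kappa,T)/L .
$$
This proves tightness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LineThm}{\rm(a)}]
Write $u^\nu(t)=\Phi_tu_0^\nu$. Choose $\kappa$ with $R(\kappa,u_0)<1$, and a small $\delta$ with $R(\lambda_\delta,u_0)<1$.

For fixed $k$, $\kappa$ and $\delta$, the number $F_k(0)$ is a continuous function of the initial datum near $u_0$ in $X$. This follows from Lemma \ref{Jost} and the continuity of $\B$. For $0\le t\le T$ only finitely many $k$ occur. So \eqref{Key} and \eqref{Near} give
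\begin{multline*}
\limsup_{\nu,\nu'\to\infty}\ \sup_{0\le t\le T}\Big|\int f\cdot\big(u^\nu(t)-u^{\nu'}(t)\big)dx\Big|\\
\le2C_fR(\kappa,u_0)^{1/2}+C(f,\kappa,T)\big(\delta+R(\lambda_\delta,u_0)^{1/2}\big).
\end{multline*}
By \eqref{Rays} the last term tends to zero along a sequence $\delta\to0$. The remaining term can then be made arbitrarily small by the choice of $\kappa$. So the left side vanishes for every $f$, and by Lemma \ref{Compact} the sequence $u^\nu$ is Cauchy in $C^0([0,T],X)$.

Negative times follow from the symmetry $u(t,x)\mapsto-u(-t,x)$, which replaces $Q$ by $-Q$ and preserves $R(\kappa,\cdot)$ for real $\kappa$.

Interlacing two approximating sequences shows that the limit $\Phi_tu_0$ depends only on $u_0$. By continuity $R(\lambda,\Phi_tu_0)=R(\lambda,u_0)$, so the limit is taut. If taut maps $v^\nu$ converge to $u_0$, choose smooth data whose trajectories are within $1/\nu$ of those of $v^\nu$ on $[-T,T]$. These data converge to $u_0$, so $\Phi_tv^\nu\to\Phi_tu_0$ uniformly on $[-T,T]$. This proves joint continuity, and the group law follows by approximation.
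\end{proof}

\section{Maps of the real line that are not taut}\label{SecNot}

In this section we prove Theorem \ref{LineThm}(b). We first show that the missing length is carried by a set on which $m_\lambda$ points opposite to $u$.

\begin{lem}\label{Locate}
For every $u\in X$ there is a set $\Sigma\subset\R$ with $2|\Sigma|=D(u)$ and the following property. For $\lambda=r$ and for $\lambda=r(1+i)$, we have $\rho_\lambda\to2\cdot\mathbf 1_\Sigma$ in $L^1(\R)$ as $r\to\infty$ outside a thin set.
\end{lem}

\begin{proof}
Let $\Psi(z,x)$, $x<z\le\infty$, be the transfer matrix of $\varphi_x=\frac\lambda2(\hat u-I)\varphi$. It exists for $z=\infty$ by the proof of Lemma \ref{Jost}. Its operator norm satisfies $|\Psi|\le1$, and $|\det\Psi(z,x)|=e^{-\kappa(z-x)}$.

Apply Theorem \ref{Hayman} to $-2\log|\varphi(x)|$ and to $-2\log|\Psi(z,x)|$. Call the resulting constants $d(x)$ and $d(x,z)$. By \eqref{Trace}, the function $d(x)$ is nondecreasing and $2$-Lipschitz, tends to $0$ at $-\infty$, and is at most $d(\infty):=D(u)$. Since $d(x,z)$ is an infimum,
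\begin{equation}\label{Upper}
d(x,z)\le\int_x^z(1-u\cdot m)
\end{equation}
for any $\lambda$ and any solution $m$ of the first equation in \eqref{my}.

Let $x_1<x_2<x_3\le\infty$. Put $e=\varphi(x_2)/|\varphi(x_2)|$, and let $e^\perp$ be a unit vector orthogonal to $e$. Every invertible $2\times2$ matrix $A$ satisfies $|A^*e^\perp|=|\det A|\,|A^{-1}e|$. Inserting $I=ee^*+e^\perp(e^\perp)^*$ between $\Psi(x_3,x_2)$ and $\Psi(x_2,x_1)$, we obtain
$$
|\Psi(x_3,x_1)|\le\frac{|\varphi(x_3)|}{|\varphi(x_2)|}+e^{-\kappa(x_2-x_1)}\frac{|\varphi(x_1)|}{|\varphi(x_2)|}.
$$
Take logarithms and let $\lambda=\kappa\to\infty$ outside a thin set. This gives
\begin{equation}\label{Three}
d(x_1,x_3)\ge\min\big\{d(x_3)-d(x_2),\ 2(x_2-x_1)-d(x_2)+d(x_1)\big\}.
\end{equation}

Let $x_2$ be a Lebesgue point of $u$ at which $d$ is differentiable, and take $x_1=x_2-h$ and $x_3=x_2+h$. Using \eqref{Upper} with $\lambda=1$ and $m(x_2)=u(x_2)$, we get $d(x_1,x_3)=o(h)$. By \eqref{Three}, $d'(x_2)\in\{0,2\}$.

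Next take $x_2=x_1+1$ and $x_3=\infty$, and let $x_1\to\infty$. Using \eqref{Upper} with $m=m_\lambda$, where $a(\lambda,u)\ne0$, we get $d(x_1,\infty)\to0$. The second entry of the minimum in \eqref{Three} tends to $2$. Hence $d(x)\to D(u)$ as $x\to\infty$. So $\Sigma=\{d'=2\}$ has measure $D(u)/2$.

A countable union of thin sets is thin once a suitable bounded part is removed from each. Hence, outside one thin set, $\int_{-\infty}^x\rho_\lambda\to d(x)$ for all rational $x$ and for $x=\infty$. As $0\le\rho_\lambda\le2$, it follows that $\int_\Sigma\rho_\lambda\to2|\Sigma|$ and $\int_{\R\setminus\Sigma}\rho_\lambda\to0$. This is the claimed convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LineThm}{\rm(b)}]
Suppose $D(u_0)>0$. Let $E$ be the set of $r\ge1$ for which $R(r,u_0)$ or $R(r(1+i),u_0)$ is at least $D(u_0)+1$. It is thin by \eqref{Rays}.

For $r\notin E$ put $\lambda=r(1+i)$ and
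$$
n=m_r,\qquad m=m_\lambda,\qquad y=x-\int_{-\infty}^x\rho_r,\qquad\tilde y=x-\int_{-\infty}^x\rho_\lambda .
$$
We evaluate these on $u=\Phi_tu_0^\nu$, with $\nu$ so large that both values of $R$ are less than $D(u_0)+1$. Constants below do not depend on $r$, $\nu$ or $t$.

By \eqref{my} and \eqref{Cons}, $y_t=j\cdot n$ and $\tilde y_t=j\cdot m-2r\rho_\lambda$. Both tend to zero as $x\to\pm\infty$, locally uniformly in $t$. Since $j\times u=u_x$,
$$
y_t\tilde y_x-y_x\tilde y_t=u_x\cdot(n\times m)+2r\,y_x\rho_\lambda .
$$
Let $f=\arctan$ and $\Pi(t)=\int f(y)(\tilde y-y)_x\,dx$, so that $|\Pi|\le C$. Integrating by parts as in \eqref{Stokes},
$$
\Pi'=\int f'(y)\big(u_x\cdot(n\times m)+2r\,y_x\rho_\lambda\big)dx .
$$

We integrate the first term by parts once more. We have $\int|f''(y)|dx\le C$, $|n_x|=r|u\times n|$ and $|m_x|=\sqrt2\,r|u\times m|$. It follows that $\Pi'\le C+rG(r,u)$, where
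$$
G(r,u)=\int f'(y)\big(2(1-\rho_r)\rho_\lambda+3|u\times n|\,|u\times m|\big)dx .
$$
Note that $|G|\le C_0$, because $|u\times n|^2=\rho_r(2-\rho_r)$ and $|u\times m|^2=\rho_\lambda(2-\rho_\lambda)$. For every bounded interval $I$ we have shown that
\begin{equation}\label{Lower}
\int_IG(r,\Phi_tu_0^\nu)\,dt\ge-C(1+|I|)/r .
\end{equation}

Suppose now that $\Phi_tu_0^\nu\to u(t)$ in $X$ for all $t$ in a set $\mathcal T$ of positive measure. For such $t$ we have $R(\cdot,u(t))=R(\cdot,u_0)$. So the set $\Sigma_t$ that Lemma \ref{Locate} assigns to $u(t)$ has positive measure. By the same lemma, as $r\to\infty$ outside a thin set that may depend on $t$,
$$
G(r,u(t))\to-\Lambda(t):=-4\int_{\Sigma_t}f'\big(x-2|\Sigma_t\cap(-\infty,x)|\big)dx<0 .
$$
In particular the average of $G(r,u(t))$ over $[1,r_1]\setminus E$ with respect to $dr/r$ tends to $-\Lambda(t)$ as $r_1\to\infty$. So $\Lambda$ is measurable, and after shrinking $\mathcal T$ we may assume $\Lambda\ge c>0$ on $\mathcal T$.

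In \eqref{Lower}, bound the integrand by $C_0$ on $I\setminus\mathcal T$ and let $\nu\to\infty$. Then average in $r$ and let $r_1\to\infty$. By dominated convergence,
$$
c\,|I\cap\mathcal T|\le C_0\,|I\setminus\mathcal T| .
$$
This is false for small intervals about a density point of $\mathcal T$.
\end{proof}

\section{Maps of the circle into the sphere}\label{SecCircle}

We now take $M=S^1$ and regard maps as periodic functions on $\R$. There are two changes. Floquet solutions replace the Jost solution, and there is no point at infinity at which to normalize $y$. The second change is the source of the translations in Theorem \ref{CircleThm}.

Let $\Psi(\lambda,u)$ be the monodromy of \eqref{LaxX}. It is entire in $\lambda$, continuous in $u\in X$, and has determinant $1$. Let $\varrho\ge1$ be its spectral radius.

The periodic solutions of the first equation in \eqref{my} are the maps $m=[\psi]$ with $\psi$ a Floquet solution. The corresponding multiplier has modulus $\exp(\frac\kappa2\int_{S^1}u\cdot m)$. The minimum of $\frac12\|u-m\|^2$ over periodic solutions is therefore
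$$
R(\lambda,u)=1-\tfrac2\kappa\log\varrho(\lambda,u).
$$
The function $\log\varrho$ is subharmonic, being the decreasing limit of $2^{-k}\log|\Psi^{2^k}|$. So $\kappa R$ is again nonnegative and superharmonic, and \eqref{Rays} and \eqref{Equi} hold.

If $R<1$, the dominant multiplier is simple. The dominant Floquet solution is then unique up to a scalar, and $m_\lambda=[\psi]$ depends continuously on $u$, uniformly in $x$.

Equation \eqref{LaxT} has periodic coefficients. So along a smooth solution the monodromy changes by conjugation, and a dominant Floquet solution stays dominant. The matrix $P(\mu)$ is periodic too, so $\B$ preserves $\operatorname{tr}\Psi(\mu,\cdot)$ and maps dominant solutions to dominant solutions. Thus $R$ is conserved by both $\Phi_t$ and $\B$.

Assume $R(\kappa,u)\le\frac12$, and put $L=1-R(\kappa,u)$. Then $y(x+1)=y(x)+L$. For $\phi\in C^\infty(S^1,\R^3)$ we take $f(y)=\phi(y/L)$, and we integrate over one period in the definitions of $F$ and $K$. The computations in Lemmas \ref{Darboux} and \ref{Step} are pointwise, apart from \eqref{Stokes}, which holds by periodicity. So Proposition \ref{Compare} holds as well, with the dominant Floquet solution in place of the Jost solution.

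\begin{proof}[Proof of Theorem \ref{CircleThm}]
For a smooth solution define $b(t)=\int_0^1(y/L-x)\,dx$, and normalize $|\psi|$ so that $b(0)=0$. By \eqref{my},
\begin{equation}\label{Shift}
b(t)=\frac1L\int_0^t\!\!\int_{S^1}j\cdot n\;dx\,dt' .
\end{equation}
The derivative of $y/L-x$ is $(R-\rho_\kappa)/L$, whose $L^1$ norm is at most $4R(\kappa,u)$. Hence $|y/L-x-b|\le4R(\kappa,u)$, and \eqref{Near} becomes
$$
\Big|F_0(t)-\int_{S^1}\phi(x)\cdot u(t,x-b(t))\,dx\Big|\le C_\phi\,R(\kappa,u(0))^{1/2}.
$$
With our normalization, $F_k(0)$ is again a continuous function of the initial datum.

Let $u_0^\nu\to u_0$ with $u_0$ taut. Choose $\kappa$ with $R(\kappa,u_0)<\frac12$, let $b^\nu_\kappa$ be the shifts \eqref{Shift}, and put $v_\kappa^\nu(t)=(\Phi_tu_0^\nu)(\cdot-b_\kappa^\nu(t))$. Letting $\delta\to0$ exactly as on the line, we find
$$
\limsup_{\nu,\nu'\to\infty}\ \sup_{|t|\le T}\Big|\int_{S^1}\phi\cdot\big(v_\kappa^\nu(t)-v_\kappa^{\nu'}(t)\big)dx\Big|\le2C_\phi\,R(\kappa,u_0)^{1/2}.
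$$
For negative times we used the symmetry $u\mapsto-u(-t,\cdot)$, which changes $b(t)$ into $b(-t)$.

By \eqref{Equi}, all translates of all the maps $\Phi_tu_0^\nu$ lie in one compact subset of $X$. On that set finitely many test functions control the distance to any given accuracy. So for every $\eta>0$, if $R(\kappa,u_0)$ is small enough, then
\begin{equation}\label{CauchyCircle}
\limsup_{\nu,\nu'\to\infty}\ \sup_{|t|\le T}\|v_\kappa^\nu(t)-v_\kappa^{\nu'}(t)\|\le\eta .
\end{equation}
Thus $\Phi_tu_0^\nu$ is Cauchy in $C^0([-T,T],X/S^1)$. Independence of the sequence, conservation of $R$, continuity and the group law follow as on the line.

For closed curves, $u=\gamma_x$ solves \eqref{SM} and $\gamma_t=j$. It remains to control the center of mass. Let $\B$ act on curves by $\gamma\mapsto\gamma-\delta m$. By Lemma \ref{Darboux}, this maps binormal flows to binormal flows.

The vector $F^*=L^{-1}\int_{S^1}\Gamma\,y_x\,dx$ satisfies $\frac d{d\theta}F^*=-L^{-1}\int_{S^1}\Omega\,dx$. So the proofs of Lemma \ref{Step} and Proposition \ref{Compare} apply to it, and its value after $k$ steps is continuous in the initial curve. Finally,
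$$
\Big|F^*-\int_{S^1}\gamma\,dx\Big|\le C\big(R(\kappa,u)+1/\kappa\big).
$$
By \eqref{Rays} the right side tends to zero along a sequence $\kappa\to\infty$. The previous argument shows that the centers of mass converge, locally uniformly in $t$.
\end{proof}

\begin{remark}{\rm
For $V\in C^\infty(\R^3,\R^3)$, smooth binormal flows of closed curves satisfy
$$
\frac d{dt}\int_{S^1}V(\gamma)\cdot\gamma_x\,dx=-\int_{S^1}\big((\gamma_x\cdot\nabla)\operatorname{curl}V\big)(\gamma)\cdot\gamma_x\,dx .
$$
Both integrals are continuous on $H^1/S^1$. So the curves in Theorem \ref{CircleThm} solve the binormal flow in the weak form of \cite{JS2}, and they have unit speed at all times.
}\end{remark}

\section{Maps of critical Sobolev regularity}\label{SecSob}

In this section $M$ is $\R$ or $S^1$, and $\kappa\ge1$ is real. Define
$$
\omega(u,\kappa)=\kappa\int_{|z|\le1/\kappa}\|u(\cdot+z)-u\|^2\,dz .
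$$
By \eqref{Equi},
\begin{equation}\label{OmegaR}
\omega(u,\kappa)\le36\,R(\kappa,u)\qquad\text{for all }u\in X .
\end{equation}
The converse holds under a smallness condition at the single scale $1/\kappa$.

\begin{lem}\label{Converse}
There are absolute constants $\eta_0,C>0$ such that $\kappa\,\omega(u,\kappa)\le\eta_0$ implies $R(\kappa,u)\le C\omega(u,\kappa)$.
\end{lem}

\begin{proof}
Write $\omega=\omega(u,\kappa)$, and let $\bar u(x)$ be the average of $u$ over $[x,x+1/\kappa]$. The mean square deviation of $u$ from $\bar u(x)$ on this interval is at most $\kappa\omega$. So $|\bar u|\ge\frac12$ if $\eta_0\le\frac14$. The map $e=\bar u/|\bar u|$ satisfies
$$
|u-e|\le2|u-\bar u|,\qquad|e_x|\le2\kappa\,|u(\cdot+1/\kappa)-u| .
$$
Hence $g=\kappa|u-e|^2+\kappa^{-1}|e_x|^2$ satisfies $\int g\le C\kappa\omega\le C\eta_0$.

For a solution $m$ of \eqref{Bike} put $p=1-m\cdot e=\frac12|m-e|^2$. Then $|\pi_me|^2=p(2-p)$. Since $e_x\perp e$, we also have $|m\cdot e_x|\le|\pi_me|\,|e_x|$. Therefore
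$$
p_x\le-\kappa|\pi_me|^2+|\pi_me|\big(\kappa|u-e|+|e_x|\big)\le-\tfrac\kappa2\,p(2-p)+g .
$$

On the line $p(-\infty)=0$, so $p\le\int g\le1$ if $\eta_0$ is small. On the circle, $p(0)\le\frac12$ implies $p\le1$ on $[0,1]$, and then $p(1)\le\frac12e^{-\kappa/2}+\int g\le\frac12$. Brouwer's theorem gives a periodic solution with $p\le1$.

In both cases $p_x\le-\frac\kappa2p+g$, so $\int p\le\frac2\kappa\int g$. Thus $R(\kappa,u)\le\|u-e\|^2+2\int p\le C\omega$.
\end{proof}

For $\frac12\le s<1$ put
$$
\Theta_s(u,\kappa_1)=\int_{\kappa_1}^\infty\kappa^{2s-1}\omega(u,\kappa)\,d\kappa .
$$
Let $\mathcal F$ be the Fourier transform, with sums in place of integrals on the circle. By Plancherel's theorem, with constants that depend only on $s$,
\begin{equation}\label{Planch}
\omega(u,\kappa)\simeq\int\frac{|\mathcal Fu_x|^2}{(\kappa+|\zeta|)^2}\,d\zeta,\qquad
\Theta_s(u,\kappa)\simeq\int\frac{|\mathcal Fu_x|^2}{(\kappa+|\zeta|)^{2-2s}}\,d\zeta .
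\end{equation}
In particular $\kappa\,\omega(u,\kappa)\le C\,\Theta_s(u,\kappa)$. The right side tends to zero as $\kappa\to\infty$, uniformly on compact subsets of $X^s$.

\begin{proof}[Proof of Proposition \ref{Examples}]
Case (i) follows from Lemma \ref{Converse} and the last observation.

In case (ii), a solution of \eqref{Bike} satisfies
$$
(m\cdot e)_x\ge\kappa c-|e_x|-\kappa|m\cdot e| .
$$
For large $\kappa$ the condition $m\cdot e\ge0$ is therefore preserved as $x$ increases. On the line it holds for $m_\kappa$. On the circle it holds for some periodic solution, by Brouwer's theorem. For this $m$ we have $|u+m|\ge c$, and so $1-u\cdot m\le2c^{-2}|\pi_mu|^2$.

Let $v\in X^\infty$, with $v=Q$ outside a compact set if $M=\R$. On any bounded interval $I\subset M$, or on the whole circle,
$$
\int_I|\pi_mu|^2=\frac1\kappa\int_Iu\cdot m_x\le\|u-v\|\,\|\pi_mu\|_{L^2(I)}+\frac{2+\|v_x\|_{L^1}}\kappa .
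$$
Hence $\limsup_{\kappa\to\infty}R(\kappa,u)\le2c^{-2}\|u-v\|^2$, which can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SobThm}]
For $s\ge\frac12$, $X^\infty$ is dense in $X^s$ (see \cite{BN} for the endpoint). Let $u_0^\nu\in X^\infty$ converge in $X^s$ to $u_0$, which is taut by Proposition \ref{Examples}. Write $u^\nu(t)=\Phi_tu_0^\nu$.

There is $\kappa_0$ such that Lemma \ref{Converse} applies to every $u_0^\nu$ for all $\kappa\ge\kappa_0$. By \eqref{OmegaR} and the conservation of $R$,
$$
\omega(u^\nu(t),\kappa)\le36R(\kappa,u_0^\nu)\le C\omega(u_0^\nu,\kappa)\qquad(\kappa\ge\kappa_0,\ t\in\R).
$$
Consequently
\begin{equation}\label{Tails}
\sup_{t\in\R}\Theta_s(u^\nu(t),\kappa_1)\le C\,\Theta_s(u_0^\nu,\kappa_1)\qquad(\kappa_1\ge\kappa_0).
\end{equation}
By \eqref{Planch}, this bounds $u^\nu_x$ in $H^{s-1}$ for all time. It also makes the high-frequency tails of $u^\nu(t)$ small in $H^s$, uniformly in $\nu$ and $t$. So convergence in $X$ implies convergence in $X^s$. On the line, Theorem \ref{LineThm}(a) now gives convergence in $C^0([-T,T],X^s)$.

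On the circle we obtain convergence in $C^0([-T,T],X^s/S^1)$, and we must remove the quotient. Fix $\kappa$ with $R(\kappa,u_0)<\frac12$. In \eqref{Shift},
$$
\int_{S^1}j\cdot n\,dx=\langle u_x,\,n\times u\rangle_{H^{-1/2},H^{1/2}} .
$$
By \eqref{Bike}, $n\in H^1$ depends continuously on $u\in X$. So this expression is a translation-invariant continuous function on $\{u\in X^{1/2}:R(\kappa,u)<1\}$. It follows that $b_\kappa^\nu$ converges uniformly on $[-T,T]$.

Translations act equicontinuously on compact subsets of $X$. Hence \eqref{CauchyCircle} holds with $u^\nu$ in place of $v_\kappa^\nu$. As $\eta$ is arbitrary, $u^\nu$ converges in $C^0([-T,T],X)$, and then in $C^0([-T,T],X^s)$ by \eqref{Tails}.

On both domains, continuity and the group law follow as in Section \ref{SecLine}, and the extension is unique by density. For a test function $\phi$, the pairing $\int\phi\cdot j=\langle u_x,\phi\times u\rangle$ is continuous on $X^{1/2}$. So the limit solves the equation in distributions.

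Finally let $s<\frac12$ and $M=\R$. Let $u_0\in X$ be a step function with finitely many jumps, chosen as in \eqref{Spur}. Smoothing the jumps over short intervals gives maps $u_0^\nu\in X^\infty$ that converge to $u_0$ in $H^s$. By Theorem \ref{LineThm}(b), $\Phi_tu_0^\nu$ diverges in $X$ for almost every $t$. For $M=S^1$ see \cite{JS1}.
\end{proof}

\section{Other targets and remaining questions}\label{SecOther}

The round metric enters through the Lax pair, which supplies both the conserved quantity $R$ and the map $\B$. Compact Hermitian symmetric targets have analogous structures, and we expect similar theorems for them, but we have not proved these. For a general \K target, which is the setting of \cite{RRS,WZ}, neither structure is available. Our method then says nothing about rough data.

Three questions remain for the sphere. First, our solutions are unique as limits of smooth solutions. We do not prove that they are the only distributional solutions in $C^0(\R,X^{1/2})$. Second, we have proved that tautness is necessary only on the line. The argument of Section \ref{SecNot} uses a bounded increasing function of $y$, which has no periodic counterpart. Third, Theorem \ref{CircleThm} provides a canonical evolution of a regular polygon. It would be interesting to show that this evolution is a skew polygon at rational times, as predicted in \cite{dHV}.

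\begin{thebibliography}{NSVZ}

\bibitem[BV1]{BV1} V. Banica, L. Vega, The initial value problem for the binormal flow with rough data, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015), 1423--1455.

\bibitem[BV2]{BV2} V. Banica, L. Vega, Evolution of polygonal lines by the binormal flow, Ann. PDE 6 (2020), no. 1.

\bibitem[BLPT]{BLPT} G. Bor, M. Levi, R. Perline, S. Tabachnikov, Tire tracks and integrable curve evolution, Int. Math. Res. Not. (2020), 2698--2768.

\bibitem[BN]{BN} H. Brezis, L. Nirenberg, Degree theory and BMO, I, Selecta Math. 1 (1995), 197--263.

\bibitem[CSU]{CSU} N.-H. Chang, J. Shatah, K. Uhlenbeck, Schr\"odinger maps, Comm. Pure Appl. Math. 53 (2000), 590--602.

\bibitem[dHV]{dHV} F. de la Hoz, L. Vega, Vortex filament equation for a regular polygon, Nonlinearity 27 (2014), 3031--3057.

\bibitem[D]{D} W.-Y. Ding, On the Schr\"odinger flows, Proc. ICM (Beijing, 2002), Vol. II, 283--291.

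\bibitem[GMI]{GMI} O. Gamayun, Y. Miao, E. Ilievski, Domain-wall dynamics in the Landau--Lifshitz magnet and the classical-quantum correspondence for spin transport, Phys. Rev. B 99 (2019), 140301.

\bibitem[GRV]{GRV} S. Guti\'errez, J. Rivas, L. Vega, Formation of singularities and self-similar vortex motion under the localized induction approximation, Comm. Partial Differential Equations 28 (2003), 927--968.

\bibitem[HL]{HL} B. Hambly, T. Lyons, Uniqueness for the signature of a path of bounded variation and the reduced path group, Ann. of Math. 171 (2010), 109--167.

\bibitem[HKV]{HKV} B. Harrop-Griffiths, R. Killip, M. Visan, Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$, Forum Math. Pi 12 (2024), e6.

\bibitem[Ha]{H} W. K. Hayman, Questions of regularity connected with the Phragm\'en--Lindel\"of principle, J. Math. Pures Appl. 35 (1956), 115--126.

\bibitem[Ho]{Ho} T. Hoffmann, Discrete Hashimoto surfaces and a doubly discrete smoke-ring flow, in: Discrete Differential Geometry, Oberwolfach Semin. 38, Birkh\"auser, 2008, 95--115.

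\bibitem[JS1]{JS1} R. L. Jerrard, D. Smets, On Schr\"odinger maps from $T^1$ to $S^2$, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 637--680.

\bibitem[JS2]{JS2} R. L. Jerrard, D. Smets, On the motion of a curve by its binormal curvature, J. Eur. Math. Soc. 17 (2015), 1487--1515.

\bibitem[KV]{KV} R. Killip, M. Visan, KdV is well-posed in $H^{-1}$, Ann. of Math. 190 (2019), 249--305.

\bibitem[NSVZ]{NSVZ} A. Nahmod, J. Shatah, L. Vega, C. Zeng, Schr\"odinger maps and their associated frame systems, Int. Math. Res. Not. (2007), rnm088.

\bibitem[O]{O} T. Oh, A remark on norm inflation with general initial data for the cubic nonlinear Schr\"odinger equations in negative Sobolev spaces, Funkcial. Ekvac. 60 (2017), 259--277.

\bibitem[PSW]{PSW} U. Pinkall, B. Springborn, S. Wei\ss mann, A new doubly discrete analogue of smoke ring flow and the real time simulation of fluid flow, J. Phys. A 40 (2007), 12563--12576.

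\bibitem[RRS]{RRS} I. Rodnianski, Y. A. Rubinstein, G. Staffilani, On the global well-posedness of the one-dimensional Schr\"odinger map flow, Anal. PDE 2 (2009), 187--209.

\bibitem[SSB]{SSB} P.-L. Sulem, C. Sulem, C. Bardos, On the continuous limit for a system of classical spins, Comm. Math. Phys. 107 (1986), 431--454.

\bibitem[Tab]{Tab} S. Tabachnikov, On the bicycle transformation and the filament equation: results and conjectures, J. Geom. Phys. 115 (2017), 116--123.

\bibitem[Tak]{T} L. A. Takhtajan, Integration of the continuous Heisenberg spin chain through the inverse scattering method, Phys. Lett. A 64 (1977), 235--237.

\bibitem[WZ]{WZ} S. Wang, Y. Zhou, Periodic Schr\"odinger map flow on K\"ahler manifolds, arXiv:2302.09969.

\bibitem[ZGT]{ZGT} Y. Zhou, B. Guo, S. Tan, Existence and uniqueness of smooth solution for system of ferro-magnetic chain, Sci. China Ser. A 34 (1991), 257--266.

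\end{thebibliography}

\end{document}
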